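\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathcal Q}
\newcommand{\F}{\mathcal F}
\newcommand{\Rel}{\mathcal R}
\newcommand{\Fav}{\operatorname{Fav}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title[Favard length and Kahane's Besicovitch set]
{On the exact size of Kahane's Besicovitch set and the Favard length of the four-corner Cantor set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Favard length of the $n$-th generation of the four-corner Cantor set is $(\kappa+o(1))(\log n)/n$, with an explicit constant $\kappa\approx4.90$. Thus the lower bound of Bateman and Volberg has the right order. By duality we obtain an asymptotic formula for the area of the $\delta$-neighborhood of Kahane's Besicovitch set. Its sharp Minkowski gauge is $r^2\log(1/r)/\log\log(1/r)$.
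\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A \emph{Besicovitch set} is a compact planar set of area zero with a unit segment in each direction. Such a set has dimension 2 \cite{Davies}, so its size has to be measured on a logarithmic scale. By C\'ordoba \cite{Cordoba}, its $\delta$-neighborhood has area at least $c/\log(1/\delta)$, and Keich \cite{Keich} showed that this order is attained. Chen, Yan and Zhong \cite{CYZ} constructed examples whose Hausdorff gauge is arbitrarily close to $r^2\log(1/r)$. These sets are tuned scale by scale. This paper is about the classical self-similar example, where no tuning is possible.

Let $\mathcal C_0=[0,1]$, $\mathcal C_n=\{0,\frac34\}+\frac14\mathcal C_{n-1}$ and $\mathcal C=\bigcap_n\mathcal C_n$. Kahane's set \cite{Kahane} is
$$\mathbf B=\big\{\big(x,(1-x)u+\tfrac12xv\big):\ 0\le x\le1,\ u,v\in\mathcal C\big\}.$$
It contains a segment of every slope in $[-1,\frac12]$, so finitely many rotated copies of it form a Besicovitch set. As in Besicovitch's duality \cite{Bes}, its vertical sections are scaled projections of the four-corner Cantor set $\mathcal C\times\mathcal C$. The size of $\mathbf B$ is therefore governed by the \emph{Favard length}
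$$\Fav(\mathcal K_n)=\frac1\pi\int_0^\pi|\operatorname{proj}_\theta\mathcal K_n|\,d\theta,\qquad \mathcal K_n=\mathcal C_n\times\mathcal C_n .$$

Peres and Solomyak \cite{PS} asked for the rate of decay of $\Fav(\mathcal K_n)$ and proved the first explicit upper bound. Nazarov, Peres and Volberg \cite{NPV} obtained $n^{-1/6+\eps}$; see Marshall \cite{Marshall} for improved power laws. From below, Mattila's bound $c/n$ \cite{Mattila} was raised to $c(\log n)/n$ by Bateman and Volberg \cite{BV}. Sharp rates are known for random Cantor sets, by \cite{PS} and by Chang, Shmerkin and Suomala \cite{CSS}. The very recent preprint \cite{recent} also concerns $\Fav(\mathcal K_n)$. Its full text was not available to us, so we cannot compare results with it, and nothing from it is used here.

Our main result is an asymptotic formula.

\medskip
\noindent\textbf{Theorem A.} \emph{As $n\to\infty$,}
$$\Fav(\mathcal K_n)=(\kappa+o(1))\frac{\log n}{n},\qquad
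\kappa=\frac{144}{\pi}\sum_{j\ge1}\big(4^j+4^{1-j}\big)^{-3/2}\approx4.90.$$

It follows from the same proof that Kahane's set misses C\'ordoba's bound by exactly one iterated logarithm.

\medskip
\noindent\textbf{Theorem B.} \emph{As $\delta\to0$, the $\delta$-neighborhood of $\mathbf B$ has area}
$$|\mathbf B(\delta)|=(\kappa'+o(1))\frac{\log\log(1/\delta)}{\log(1/\delta)},\qquad
\kappa'=9\log4\sum_{j\in\mathbb Z}\big(2^j+2^{-j}\big)^{-3}.$$

We prove more precisely that the whole main term comes from the slopes near $\pm2\cdot4^j$, $j\in\mathbb Z$; see Theorem \ref{thm:main}.

The proof has three parts. The first is a duality principle. A bounded oscillating function that correlates with the projected measure over $O(\log n)$ generations forces the multiplicity to grow linearly over $n$ generations. Boundedness keeps rare large multiplicities from spoiling the estimate. The second part constructs such functions. Near the slope 2 they detect an actual gap in the projection. At other slopes they are deconvolution filters. The Fourier transform of the projected measure has geometric mean about $1/|\xi|$, and away from the slope 2 it exceeds this by a factor $e^{c\sqrt{\log|\xi|}}$ on a substantial set. This small gain makes those slopes negligible. The third part shows that near the slope 2 the squares met by a line behave like a critical branching process.

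Several ideas come from earlier work. Riesz products, and the passage from high multiplicity to small projections, appear in \cite{NPV}. The geometric decomposition around the slope 2 is that of \cite{BV}. The comparison with Kolmogorov's estimate for branching processes was made for random sets in \cite{PS,CSS}. Lemma \ref{lem:good} is a Fourier decay estimate of the Erd\H{o}s--Kahane type. No theorem from these sources is needed below.

Section \ref{sec:prelim} fixes notation and contains three preliminary lemmas. The duality principle is proved in Section \ref{sec:dual}, and the test functions are constructed in Section \ref{sec:test}. Section \ref{sec:branch} treats the branching process. Theorems A and B are deduced in Section \ref{sec:end}.

\section{Notation and Preliminaries}\label{sec:prelim}

Logarithms are natural and $e(x)=e^{2\pi ix}$. Throughout, $n$ is large and
$$\ell=\lceil10^4\log n\rceil .$$
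A quantity is \emph{negligible} if it is $O(n^{-20})$.

We work with $K_n=\frac13\mathcal K_n$. The squares of \emph{level} $s$ are
$$Q=z_Q+\rho_Q[0,\tfrac13]^2,\qquad \rho_Q=4^{-s},\quad z_Q=\sum_{i=1}^sd_i4^{-i},\quad d_i\in\{0,1\}^2 .$$
They form the family $\Q_s$, and the $d_i$ are the \emph{digits} of $Q$. Let $\mu$ be the measure on $\bigcap_s K_s$ with $\mu(Q)=\rho_Q$. Put
$$\pi_t(x,y)=x+ty,\qquad \mu_t=\pi_t\mu,\qquad u_Q=\pi_tz_Q,\qquad q_n(t)=|\pi_tK_n| .$$
Until Section \ref{sec:end} we take $t\in[1,2]$, so that $\pi_tQ\subset u_Q+[0,\rho_Q]$. For a function $h$ on $\R$ we write $h_Q(x)=h((x-u_Q)/\rho_Q)$. The multiplicity functions are
$$N_{s,a}(x)=\#\{Q\in\Q_s:|x-u_Q|\le a4^{-s}\}.$$
They satisfy $\int N_{s,a}=2a$ and $N_{s,a}\lesssim_a2^s$. Let $f_s$ be the martingale obtained by averaging $\mu_t$ over the 4-adic intervals of length $4^{-s}$. Then $f_s\le N_{s,2}$. For $\omega:\Q_s\to[0,1]$ put $d(\omega)=4^{-s}\sum_Q(1-\omega_Q)$.

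Define $\sigma_s\ge0$ by $\sum_a\sigma_s(a)e(a\xi)=\prod_{i=0}^{s-1}(1+\cos2\pi4^i\xi)$. The number of pairs $P,P'\in\Q_s$ with $4^s(z_{P'}-z_P)=(a,b)$ is $4^s\sigma_s(a)\sigma_s(b)$. The weight $\sigma_s$ increases with $s$, has total mass $2^s$, and gives mass $\lesssim\sqrt L$ to any interval of length $L\ge1$. Summing over dyadic distances, we get, for every $p\in\R^2$ and $s\geq1$,
\begin{equation}\label{eq:energy}
\sum_{|(a,b)+p|\ge1/2}\frac{\sigma_s(a)\sigma_s(b)}{|(a,b)+p|}\lesssim s .
\end{equation}
For $J\ge1$, near coincidences among the $u_Q$ are measured by
$$\Rel_{s,J,p}(t)=\sum_{|(a,b)+p|\ge1/2}\frac{\sigma_s(a)\sigma_s(b)}{\big(1+J|\pi_t((a,b)+p)|\big)^2}.$$

\begin{lemma}[near coincidences]\label{lem:rel}
$\int_1^2\Rel_{s,J,p}\,dt\lesssim s/J$, uniformly in $p$.
\end{lemma}
\begin{proof}
Treating $|B|\ge|A|/4$ and $|B|<|A|/4$ separately, we have
$\int_1^2(1+J|A+tB|)^{-2}dt\lesssim(J|(A,B)|)^{-1}$. Now use \eqref{eq:energy}.
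\end{proof}

Put $m_s=1+\Rel_{s,1,0}$. The number of pairs in $\Q_s$ with $|u_P-u_{P'}|\le a4^{-s}$ is $\lesssim_a4^sm_s$. In particular $\|N_{s,a}\|_2^2\lesssim_am_s$. We also write
$$\Theta_i(\xi)=\prod_{k=1}^i\big|\cos(\pi4^{-k}\xi)\cos(\pi4^{-k}t\xi)\big|,\qquad\text{so that }\ |\widehat\mu_t|=\Theta_\infty\le\Theta_i .$$

\begin{lemma}[good slopes]\label{lem:good}
There is a set $\mathcal G\subset[1,2]$, with complement of measure $O(n^{-3})$, such that for $t\in\mathcal G$ we have $m_n\le n^4$ and
$$\Theta_i(\xi)\lesssim|\xi|^{-1/40}\qquad\text{whenever }\ 2^{\ell/2}\le|\xi|\le4^{1.1i}.$$
\end{lemma}
\begin{proof}
The first condition is handled by Lemma \ref{lem:rel}. For the second, let $i=\lceil0.9j\rceil$. The mean of $\prod_{k\le i}\cos^4(\pi4^{-k}\xi)$ over a period is $(3/8)^i$. Hence
$$\int_1^2\int_{4^j}^{4^{j+1}}\Theta_i^4\,d\xi\,dt\lesssim4^j(9/64)^{0.9j}\le4^{-j/4}.$$
Outside a set of $t$ of measure $O(4^{-j/8})$, the inner integral is at most $4^{-j/8}$. As $\Theta_i$ is $\pi$-Lipschitz, it is then $O(4^{-j/40})$ on $[4^j,4^{j+1}]$. Take the union over $j\ge\ell/4-1$, and note that $\Theta_i$ decreases in $i$.
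\end{proof}

Two squares of level $s\ge r$ are \emph{$r$-far} if they have different ancestors of level $s-r$. Then $|(a,b)|\gtrsim4^r$.

\begin{lemma}[far pairs]\label{lem:far}
Let $\ell\le r\le s\le n$, and let $U\subset[1,2]$ be a union of non-overlapping intervals $I$ of length at least $4^{-r}$. For each $r$-far pair $P,P'\in\Q_s$, let $k(t,u)$ be a function on $U\times\R$ that vanishes for $|u|\ge4$ and is $4^{r-\ell}$-Lipschitz in $t$ on each $I$. It may depend on the pair. Put
$$\Sigma(t)=4^{-s}\sum_{P,P'}k\big(t,4^s(u_{P'}-u_P)\big).$$
\emph{(i)} If $k\ge0$ and $\int k(t,u)\,du$ is negligible for all $t$ in a set $E\subset U$, then $\int_E\Sigma\lesssim n^{-19}$.

\noindent\emph{(ii)} If $\int k(t,u)\,du=0$ for all $t$, and $k$ vanishes at the endpoints of each $I$, then $|\int_U\Sigma|\lesssim n^{-19}$.
\end{lemma}
\begin{proof}
A pair contributes only on the interval $T=\{t:|a+tb|<4\}$. If $T$ meets $[1,2]$, then $|b|\approx|(a,b)|\gtrsim4^r$, so $T$ meets $O(1)$ of the intervals $I$. In case (i), freeze the first variable of $k$ at a point of $T\cap I\cap E$. In case (ii), extend $k$ by zero and freeze it at a point of $T$. Freezing changes $k$ by $O(4^{-\ell})$. After the substitution $u=a+tb$, the integral in $t$ is therefore $O(n^{-20}/|b|)$. Sum by \eqref{eq:energy}.
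\end{proof}

\section{From test functions to small projections}\label{sec:dual}

Put $\widetilde q_n=\max\big(q_n-\frac18q_{\lfloor n/2\rfloor},\,0\big)$.

\begin{definition}[test system]\label{def:test}
Let $r\ge20\ell$ be an integer. Let $U\subset[1,2]$ be a union of 4-adic intervals of length $4^{10\ell-r}$, called \emph{windows}. A \emph{test system} on $U$ assigns two objects to each $t\in U$.
\begin{itemize}
\item A real function $h$ supported in $[-1,2]$, with $\int h=0$ and $|h|\le1$, which is $n^{10}$-Lipschitz in $(x,t)$ on each window.
\item A family $\F$ of squares with levels in $[r+\ell,r+2\ell]$, which is constant on each window.
\end{itemize}
We write $H=\sum_{Q\in\F}h_Q$. For $R\in\Q_r$, $H^R$ is the part of this sum with $Q\subset R$.
\end{definition}

\begin{proposition}\label{prop:dual}
Let a test system be given, and let $r/\sqrt n\le\eps\le1$, $D\ge1$ and $n^{-3}\le V\le r$. Suppose that for all $t$ in a set $E\subset U$:

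\noindent\emph{(a)} $|H|\le D\,N_{r-5\ell,10}$;

\noindent\emph{(b)} $\sum_R\omega_R\int H^R\,d\mu_t\ge V\big(1-d(\omega)/\eps\big)$ for every $\omega:\Q_r\to[0,1]$.

\noindent Then
$$\int_E\widetilde q_n\,dt\lesssim\frac{r}{\eps^2n}\Big(\frac{D|U|}{V}+\frac1{V^2}\int_U\|H\|_2^2\,dt\Big)+n^{-3}.$$
\end{proposition}

\begin{proof}
\textbf{Step 1} (the typical multiplicity). Let $k=\lceil5/\eps\rceil$ and $n'=\lfloor n/(2k)\rfloor$. Let $M=M(t)$ be the least positive integer such that, for every $i\le n'$, fewer than $\frac\eps24^i$ squares $Q\in\Q_i$ have $N_{i,15}(u_Q)>M$. Call the other squares \emph{light}.

By minimality, for some $i\le n'$ at least $\frac\eps24^i$ squares project into $\{N_{i,16}\ge M\}$. This set has measure at most $32/M$. Self-similarity in the remaining squares gives $q_{m+n'}\le32/M+(1-\frac\eps2)q_m$ for all $m$. Iterating $k$ times,
\begin{equation}\label{eq:qM}
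\widetilde q_n\le64/(\eps M).
\end{equation}
We may thus ignore the slopes with $M>n$.

\textbf{Step 2} (far pairs). Let $s$ run over the multiples of $2r$ in $[0,n'-2r]$. There are $\approx\eps n/r$ of them. Put
$$H_s=\sum_{P\in\Q_s}H_P=\sum_{R\in\Q_{s+r}}(\varphi^R)_R .$$
Each $\varphi^R$ is a sum of functions $h_Q$ with levels in $[\ell,2\ell]$, and is supported in $[-1,2]$. We abbreviate $(\varphi^R)_R$ to $\varphi_R$. Since $N_{i,2}\lesssim2^i$, the function $\varphi^R$ is bounded by $\Lambda=4^{4\ell}$ and is $\Lambda$-Lipschitz in $(x,t)$ on each window. It also has a primitive supported in $[-1,2]$ of size $O(2^{-\ell})$. For $t\in\mathcal G$ we have $\|\varphi^R\|_2\lesssim\ell n^2$.

Let $0\le\zeta(t)\le1$ be supported in $U$, vanish at the endpoints of the windows, equal 1 outside a fraction $2n^{-3}$ of each window, and be $n^34^{r-10\ell}$-Lipschitz. The pairs $R,R'$ that are not $r$-far contribute exactly $\|H\|_2^2$ to $\|H_s\|_2^2$. Apply Lemma \ref{lem:far}(ii) with $k=\zeta(t)\int\varphi^R(x)\varphi^{R'}(x-u)\,dx$. It gives
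\begin{equation}\label{eq:L2}
\int\zeta\,\|H_s\|_2^2\,dt\le\int_U\|H\|_2^2\,dt+O(n^{-19}).
\end{equation}

Next take $k=|\int\varphi^R(x+u)\,d\mu_t(x)|$. Then $\int k\,du\lesssim\|\widehat{\varphi^R}\,\widehat\mu_t\|_2$, and this is negligible for $t\in\mathcal G$. Indeed, for $|\xi|\le2^{\ell/2}$ we have $|\widehat{\varphi^R}(\xi)|\lesssim2^{-\ell}|\xi|$, and for larger $|\xi|$ we use Lemma \ref{lem:good}. By Lemma \ref{lem:far}(i) and Markov's inequality, after discarding a set of measure $O(n^{-3})$ we may assume that $t\in\mathcal G$, that $\zeta(t)=1$, and that for all $s$
\begin{equation}\label{eq:farabs}
\sum_{R,R'\ r\text{-far}}\Big|\int\varphi_R\,d\pi_t(\mu|_{R'})\Big|\le n^{-10}.
\end{equation}

\textbf{Step 3} (correlation where the multiplicity is small). Fix $t\in E$ and $s$, and put $j=s+r-5\ell$, $j'=s+r+5\ell$. Choose a $4^j$-Lipschitz function $0\le w\le1$ that equals 1 within $2\cdot4^{-j}$ of the set $\{u_Q:Q\in\Q_j\text{ light}\}$ and vanishes beyond distance $3\cdot4^{-j}$. On the support of $w$ we have $N_{j,10}\le M$. Hence $f_j\le M$ there, and $|H_s|\le DM$ by (a).

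Up to an error $O(\Lambda4^{-5\ell}m_n)$, which is negligible,
$$\int wH_s\,d\mu_t=\sum_Rw(u_R)\int\varphi_R\,d\mu_t .$$
The far pairs on the right are controlled by \eqref{eq:farabs}. To the others we apply (b) inside each $P\in\Q_s$, with $\omega_R=w(u_R)$. The average of $d(\omega)$ over $P$ is less than $\eps/2$. So the right side is at least $V/2-n^{-10}$.

Replacing $\mu_t$ by $f_{j'}$ on the left costs $O(\Lambda4^{-5\ell}m_n)$ again. Also $wf_j$ has variation $O(M)$ on the support of each $\varphi_R$, so integration by parts gives $|\int wH_sf_j|\lesssim M2^{-\ell}$. With $G=f_{j'}-f_j$ we conclude that
\begin{equation}\label{eq:corr}
\int wH_sG\ge V/3 .
\end{equation}

\textbf{Step 4} (convexity). Let $\Phi(z)=z^2/(z+M)$. The numbers $\int\Phi(f_i)$ increase with $i$ and lie in $[0,1]$. So the increments
$$B_s=\int\big(\Phi(f_{j'})-\Phi(f_j)\big)=\int\frac{M^2G^2}{(f_j+M)^2(f_{j'}+M)}\ge\frac14\int_{w\neq0}\frac{G^2}{2M+|G|}$$
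have sum at most 1. Split \eqref{eq:corr} according to whether $|G|\le M$. This gives
$$V/3\le(12MB_s)^{1/2}\|H_s\|_2+12DMB_s ,$$
and so $1/M\lesssim B_s(\|H_s\|_2^2/V^2+D/V)$. Choose $s$ such that $B_s\lesssim r/(\eps n)$ and $\|H_s\|_2^2$ is at most three times its average over $s$. Integrate in $t$ and use \eqref{eq:qM} and \eqref{eq:L2}. This proves Proposition \ref{prop:dual}.
\end{proof}

\section{Construction of test functions}\label{sec:test}

For $\eta=4^{-j}$, $j\ge1$, let $A_\eta=[2-4\eta,2-\eta]$. The aim of this section is the following upper bound.

\begin{theorem}\label{thm:upper}
If $\eta\le\ell^{-2}$, then $\int_{A_\eta}q_n\lesssim1/n$. If $\eta\ge\ell^{-2}$, then
$$\int_{A_\eta}q_n\lesssim\frac{\log n}{n}\,e^{-c\sqrt{\log\log n}}.$$
\end{theorem}

It is enough to prove these bounds for $\widetilde q_n$, the second one in the larger range $\eta\ge\ell^{-3}$. Indeed,
$$q_n\le\sum_{2^i\le\sqrt n}8^{-i}\,\widetilde q_{\lfloor2^{-i}n\rfloor}+O(n^{-3/2}).$$

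\subsection{Slopes near 2}\label{sec:near}
Let $\eta=4^{-j}$ be small and $t=2-\theta\in A_\eta$. Then $\pi_tK_0=[0,L]$ with $L=1-\theta/3$. The four squares of level 1 project to intervals of length $L/4$ starting at
$$0,\qquad\tfrac14,\qquad\tfrac12-\tfrac\theta4,\qquad\tfrac34-\tfrac\theta4 .$$
There is a gap of length $\theta/12$ just before the second interval, and another just before the fourth. The second and third overlap in an interval of length $\theta/6$. Let $\gamma$ be $1$ on the overlap, $-1$ on the gaps, and $0$ elsewhere. Then $\int\gamma=0$ and $\int\gamma^2=\theta/3$.

Let $h(x)=\phi((x-\frac14)/\eta)$. Here $\phi$ is odd, Lipschitz and supported in $[-\frac1{12},\frac1{12}]$, with $0\le\phi\le1$ on the positive axis and $\phi=1$ on $[c_0,\frac1{24}]$. The negative part of $h$ lies in the first gap, and $\mu_t([0,\delta])\approx\delta$ for $\delta\le1$. So if $c_0$ is a small constant, then $\int h\,d\mu_t\ge c\eta$.

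The \emph{core} of $Q$ is $u_Q+\rho_Q[\frac15,\frac45]$. It contains the supports of $h_Q$ and $\gamma_Q$. Call $Q$ \emph{regular} if its digits contain no run of $j-2$ copies of $(0,0)$, and no such run of $(1,1)$. At level $s$, all but a fraction $32s\eta$ of the squares are regular.

\begin{lemma}\label{lem:core}
The core of a regular square $Q$ misses $\pi_tQ'$ for every square $Q'$ disjoint from $Q$. It also misses the supports of $h_A$ and $\gamma_A$ for every proper ancestor $A$ of $Q$.
\end{lemma}
\begin{proof}
Otherwise, by the description above, there is a square $A'\supset Q$ such that a point of the core is within $\theta\rho_{A'}$ of an endpoint of $\pi_tA'$. Since the core is at distance at least $\rho_Q/6$ from the endpoints of $\pi_tQ$, the square $Q$ is at least $j-2$ generations below $A'$. Since $\theta\le4^{1-j}$, the first $j-2$ digits of $Q$ after those of $A'$ are all $(0,0)$ or all $(1,1)$. This contradicts regularity.
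\end{proof}

\begin{proof}[Proof of the first bound in Theorem \ref{thm:upper}]
We may assume $\eta\ge1/n$. Take $r=20\ell$ and $U=E=A_\eta$, and let $\F$ consist of all regular squares with levels in $[r+\ell,r+2\ell]$. By Lemma \ref{lem:core} the functions $h_Q$, $Q\in\F$, have disjoint supports, and $\int h_Q\,d\mu_t\ge c\eta\rho_Q$. At each level, at least half of the squares are regular. Thus $\|H\|_2^2\lesssim\ell\eta$, and Proposition \ref{prop:dual} applies with $D=1$, $\eps=\frac12$ and $V=c\ell\eta/2$. It gives $\int_{A_\eta}\widetilde q_n\lesssim1/n$.
\end{proof}

\subsection{The other slopes}
In this subsection $J=4^g$ and $\ell\le J\le n^2$, so $g$ is large. Write
$$\Pi_s(\xi)=\sum_{a,b}\sigma_s(a)\sigma_s(b)\,e\big((a+tb)\xi\big)\ge0 .$$
Fix a smooth $\chi\ge0$ supported in $[1,2]$ with $\int\chi=1$, and let $d\nu=J^{-1}\chi(\xi/J)\,d\xi$.

\begin{lemma}[large Fourier coefficients]\label{lem:large}
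There are an absolute constant $c_1>0$ and a set $\mathcal V_g\ni0$ of $g^{O(1)}$ points $p\in\R^2$, all with $|p|\le g^{10}$, with the following property. Suppose that $t\le2-J^{-3/4}$ and $\sum_{p\in\mathcal V_g}\Rel_{s,J,p}(t)\le g^{-100}$. Let $\Xi$ be the set of $\xi\in[J,2J]$ such that
$$|\widehat\mu_t(\xi)|\ge e^{c_1\sqrt g}/J,\qquad |\cos\pi4^{-i}\xi|,\ |\cos\pi4^{-i}t\xi|\ge g^{-10}\quad(i\ge1).$$
Then $\int_\Xi\Pi_s\,d\nu\ge g^{-2}$.
\end{lemma}

\begin{proof}
Put $x=\xi/J$ and $g'=g-\lceil20\log_4g\rceil$, and define
\begin{gather*}
\psi(y)=\sum_{k\le g^{12}}\frac{(-1)^{k+1}}{k}\cos2\pi ky,\qquad
S_0(x)=\sum_{0\le i<g'}\psi(4^ix)=\sum_mc_m\cos2\pi mx,\\
S=S_0(x)+S_0(tx),\qquad X=\sum_{4g/5\le j<g'}\cos2\pi4^jx,\qquad W=(1+X/\sqrt g)^2 .
\end{gather*}
Note that $\sum|c_m|\lesssim g\log g$ and $W\le4g$. If $m=k4^i$ with $4\nmid k$, then $|c_m|\le\frac4{3k}$.

\textbf{Step 1.} We claim that
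\begin{equation}\label{eq:tilt}
\int WS\,d\nu\gtrsim\sqrt g,\qquad\int W\,d\nu\lesssim1 .
\end{equation}
Fix an index $j$ occurring in $X$. The frequencies $m\ge4^{j-1}$ of $S_0$ are $J^{1/2}$-separated, and $\frac23\le c_{4^j}\le1$. Hence
$$\int S\cos(2\pi4^jx)\,d\nu=\tfrac12c_{4^j}+\tfrac12c_m\operatorname{Re}\widehat\chi(tm-4^j)+o(1),$$
where $m\in[4^j/2,4^j]$ is the frequency for which $tm$ is closest to $4^j$. There are three cases.
\begin{itemize}
\item If $4^j/2<m<4^j$, then $|c_m|\le\frac49$.
\item If $m=4^j/2$, then $|tm-4^j|\ge J^{1/20}/2$, and the second term is $o(1)$. This is where we use that $t$ is not too close to 2.
\item If $m=4^j$, then $\operatorname{Re}\widehat\chi(4^j(t-1))\ge-\frac14$ for all but $O(1)$ values of $j$.
\end{itemize}
So for all but $O(1)$ values of $j$ the integral is at least $\frac19-o(1)$. Therefore $\int SX\,d\nu\gtrsim g$.

The nonzero frequencies of $X^2$ are integers and have bounded coefficients. Thus $|\int X^2\cos(2\pi\lambda x)\,d\nu|\lesssim1+g(1+|\lambda|)^{-2}$ for every real $\lambda$. This gives $|\int X^2S\,d\nu|\lesssim g\log g$ and $\int X^2d\nu\lesssim g$. Finally $\int S\,d\nu=O(1)$. These estimates prove \eqref{eq:tilt}.

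\textbf{Step 2.} Both $W$ and $WS$ are sums of $g^{O(1)}$ terms $e(\xi\,\pi_tp)$. The points $p$ do not depend on $t$ and satisfy $|p|<\frac12$, and the coefficients are $O(g^3)$. Put these $p$ in $\mathcal V_g$. Expand $\Pi_s$. The term $(a,b)=0$ has coefficient 1, and the other terms are controlled by $\Rel_{s,J,p}$. So \eqref{eq:tilt} remains true for the measure $\Pi_s\,d\nu$. Since $WS\lesssim g^2\log g$, there is $c>0$ such that $\{S\ge c\sqrt g\}$ has $\Pi_s\nu$-measure $\gtrsim g^{-3/2}/\log g$.

\textbf{Step 3.} Let $N=g^{10}$ and $1\le i\le g+1$. The indicator of $\{|\cos\pi4^{-i}\xi|<1/N\}$ is at most $C/N$ times a Fej\'er kernel of order $N$, evaluated at $4^{-i}\xi-\frac12$. Put its frequencies $p=(k4^{-i},0)$, $|k|<N$, in $\mathcal V_g$. The terms not controlled by $\Rel_{s,J,p}$ have $b=0$ and $|a|\le N$. They contribute
$$\lesssim\frac1N\sum_{|a|\le N}\sigma_s(a)\sum_k\big(1+J|a+k4^{-i}|\big)^{-2}\lesssim N^{-1/2}.$$
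The same argument applies to $\cos\pi4^{-i}t\xi$. For $i>g+1$ the cosines are at least $\frac12$, and their product is $\gtrsim1$. So outside a set of $\Pi_s\nu$-measure $O(g^{-4})$, all the cosines have modulus at least $g^{-10}$.

If $|\cos\pi y|\ge g^{-10}$, summation by parts gives $\psi(y)=\log|2\cos\pi y|+O(g^{-2})$. Outside the exceptional set we therefore have
$$|\widehat\mu_t(\xi)|\ge J^{-1}\exp(S-C\log^2g).$$
Together with Step 2, this proves the lemma.
\end{proof}

Let $\eps=\eps_g=\exp(-C_1\log^2g)$, where $C_1$ is a large absolute constant.

\begin{lemma}[the filter]\label{lem:filter}
For $t\in[1,2]$ there are functions $h$ as in Definition \ref{def:test}, with $|h'|\lesssim J$, and there is a number $v\in[e^{c\sqrt g}/J,1]$, such that the following hold.

\noindent\emph{(i)} If the squares of a family $\F$ have $k$ different levels, all at most $s$, then $\|\sum_{Q\in\F}h_Q\|_2^2\lesssim kJ^{-1}(1+\Rel_{s,J,0})$.

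\noindent\emph{(ii)} If $t\le2-J^{-3/4}$ and $\sum_{p\in\mathcal V_g}\Rel_{s,J,p}(t)\le\eps$, then for every $\omega:\Q_s\to[0,1]$
$$\sum_Q\omega_Q\int h_Q\,d\mu_t\ge v\big(2-d(\omega)/\eps\big).$$
\end{lemma}

\begin{proof}
Fix an even $\vartheta\ge0$ with $\vartheta(0)>0$, $\vartheta(\xi)\lesssim e^{-3\sqrt{|\xi|}}$, and $\widehat\vartheta$ supported in $[-1,1]$. One can take $\prod_k(\sin(a_k\xi)/a_k\xi)^2$ with $a_k=ck^{-3/2}$. Put $\Gamma=e^{c_1\sqrt g}$ and
\begin{gather*}
\mathcal M(\xi)=\sup_\zeta|\widehat\mu_t(\zeta)|\,e^{-\sqrt{|\xi-\zeta|}},\qquad
b=\min\Big(1,\frac{\Gamma^2}{J^2\mathcal M^2}\Big)\one_{J\le|\xi|\le2J},\\
\widehat h(\xi)=c\,\Gamma^{-1}(\xi/J)^2\,(\vartheta*b)(\xi)\,\widehat\mu_t(\xi),\qquad\Psi=\widehat h\,\overline{\widehat\mu_t}\ge0 .
\end{gather*}
Then $h$ is real, has mean zero and is supported in $[-1,2]$. With $\tau(\xi)=\min(\xi^2,\xi^{-4})$, the definition of $\mathcal M$ gives
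$$|\widehat h(\xi)|\lesssim J^{-1}\tau(\xi/J),\qquad\Psi(\xi)\lesssim\Gamma J^{-2}\tau(\xi/J).$$
So $|h|\le1$ if $c$ is small, and $|h'|\lesssim J$. As functions of $t$, $\mathcal M$ is $O(J)$-Lipschitz on the support of $b$, so $b$ is $O(J^2)$-Lipschitz and $h$ is $O(J^3)$-Lipschitz.

Let $\Sigma_\omega(\xi)=2^{-s}\sum_{Q\in\Q_s}\omega_Qe(-4^su_Q\xi)$, so that $|\Sigma_1|^2=\Pi_s$. Majorizing $\tau$ by $C(1+\xi^2)^{-1}$ and expanding the square, we get
\begin{equation}\label{eq:sieve}
\int\tau(\xi/J)|\Sigma_\omega|^2\,d\xi\lesssim J\Big(4^{-s}\sum_Q\omega_Q^2+\Rel_{s,J,0}\Big).
\end{equation}
Since $\sum_i\tau(4^{-i}\xi)\lesssim1$, part (i) follows from Plancherel, Cauchy--Schwarz over the levels, and \eqref{eq:sieve}.

For (ii), let $\xi\in\Xi$. The lower bounds on the cosines give
$$\frac{|\widehat\mu_t(\zeta)|}{|\widehat\mu_t(\xi)|}\le\prod_{i\ge1}\big(1+Cg^{10}4^{-i}|\zeta-\xi|\big)^2\le\exp\big(C\log^2(g+|\zeta-\xi|)\big).$$
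Hence $\mathcal M(\xi)\le e^{C\log^2g}|\widehat\mu_t(\xi)|$. Also $\vartheta*b\gtrsim b$, because $\mathcal M$ varies by a bounded factor on unit intervals. So $\Psi\ge\Gamma J^{-2}e^{-C\log^2g}$ on $\Xi$. By Lemma \ref{lem:large}, Cauchy--Schwarz and \eqref{eq:sieve},
\begin{align*}
\sum_Q\omega_Q\int h_Q\,d\mu_t&=\int\Psi\,\Pi_s-\int\Psi\,\Sigma_{1-\omega}\overline{\Sigma_1}\\
&\ge\frac\Gamma J\Big(e^{-C\log^2g}-C'\sqrt{d(\omega)+\eps}\Big).
\end{align*}
Now $\sqrt{d+\eps}\le\sqrt\eps\,(1+d/\eps)$. If $C_1$ is large, (ii) follows with $v=C'\Gamma\sqrt\eps/J$.
\end{proof}

It remains to select squares so that $H$ is bounded by a multiplicity function of a coarser level. Put $k_g=\lceil g^2/\eps_g^2\rceil$ and $r=r_g=40\ell k_g$. Call $t$ \emph{$g$-generic} if
$$\sum_{p\in\mathcal V_g}\Rel_{r+2\ell,J,p}(t)\le\eps .$$

\begin{lemma}[selection]\label{lem:select}
Suppose that a window contains a $g$-generic slope. Then there is a family $\F$ that uses $\lfloor\ell/g\rfloor$ levels in $[r+\ell,r+2\ell]$, omits at most a fraction $\eps$ of the squares at each of these levels, and satisfies $|H|\lesssim\eps^{-1}N_{r-5\ell,10}$ on the whole window.
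\end{lemma}

\begin{proof}
We first work at the generic slope. For $i\le r$ we have $m_i\le1+J^2\Rel_{i,J,0}\le1+J^2$. So $0\le\int f_i\log f_i\lesssim g$. This entropy increases with $i$. For some $i\le7\ell(k_g-1)$, its increment from $i$ to $i+7\ell$ is therefore $O(\eps^2/g)$. By Pinsker's inequality,
$$\|f_s-f_i\|_1\le\eps/10\qquad(i\le s\le i+7\ell).$$

We select squares successively at the levels $s=i+6\ell+\kappa g$, $1\le\kappa\le\ell/g$. Let $H_{<s}$ be the sum of the $h_Q$ selected before level $s$. By Lemma \ref{lem:filter}(i) and $J\ge\ell$, we have $\|H_{<s}\|_1\le C_2$. Call a 4-adic interval $I$ of length $4^{-s}$ \emph{admissible} if
\begin{enumerate}
\item $f_s\le2f_i$ on $I$;
\item $\mu_t(31I)\le100\eps^{-1}\mu_t(I)$, where $31I$ is the concentric dilate;
\item $|H_{<s}|\le10C_2\eps^{-1}f_i$ at some point of $I$.
\end{enumerate}
The intervals violating (1), (2) and (3) have total $\mu_t$-measure at most $\eps/5$, $31\eps/100$ and $\eps/5$ respectively. Select $Q\in\Q_s$ if $\pi_tQ$ meets an admissible interval. At most a fraction $\eps$ of the squares is omitted.

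Fix $x$ and put $N=N_{i,3}(x)$. Then $f_i\le N$ within distance $4^{-i}$ of $x$. By (1) and (2), at each level $s$ only $O(N/\eps)$ selected squares have $|x-u_Q|\le5\cdot4^{-s}$. Let $s$ be the last level at which $x$ lies in $u_Q+\rho_Q[-1,2]$ for a selected $Q$. By (3), $|H_{<s}|\lesssim N/\eps$ at some point within $4\cdot4^{-s}$ of $x$. Between that point and $x$, the function $H_{<s}$ changes by
$$\lesssim\sum_{\kappa\ge1}J4^{-\kappa g}N/\eps\lesssim N/\eps .$$
Level $s$ itself adds $O(N/\eps)$. So the sum of all selected $h_Q$ is $O(\eps^{-1}N_{i,3})$.

When $t$ moves in the window, this sum changes by $O(n^{10}4^{14\ell k_g}4^{10\ell-r})$, which is less than 1. Hence it is $O(\eps^{-1}N_{i,10})$ on the whole window. Finally, let $\F$ consist of the copies of the selected squares inside all squares of level $r-5\ell-i$.
\end{proof}

\begin{proof}[Proof of the second bound in Theorem \ref{thm:upper}]
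Let $\eta\ge\ell^{-3}$. Let $g_0$ be the least $g$ with $4^{g}\ge\ell/\eta$, and $g_1$ the largest with $4^{g}\le n^2$. For $g\ge g_0$ and $t\in A_\eta$ we have $2-t\ge J^{-3/4}$.

Put $U_{g_0}=A_\eta$. Let $U_{g+1}$ be the union of the windows of length $4^{10\ell-r_{g+1}}$ in $A_\eta$ that contain a slope which is not $g$-generic. Since $r_{g+1}\ge r_g+40\ell$, each $\Rel_{r_g+2\ell,J,p}$ varies by a factor of at most 4 on such a window. By Lemma \ref{lem:rel},
$$|U_g|\le\ell\,4^{-g}e^{C\log^2g}\qquad(g_0\le g\le g_1+1).$$
Let $E_g$ be the set of $g$-generic slopes in $U_g$. The sets $E_{g_0},\dots,E_{g_1}$ and $U_{g_1+1}$ cover $A_\eta$, and $|U_{g_1+1}|\le n^{-3/2}$.

On $U_g$ we use the function $h$ of Lemma \ref{lem:filter} and the families of Lemma \ref{lem:select}, with $\F=\varnothing$ on windows that miss $E_g$. On $E_g$, the hypotheses of Proposition \ref{prop:dual} hold with $D=C/\eps$ and $V=\lfloor\ell/g\rfloor v$. Moreover,
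$$\int_{U_g}\|H\|_2^2\,dt\lesssim\frac{\ell}{J}\Big(|U_g|+\frac rJ\Big).$$
Since $r/\ell$ and $1/\eps$ are at most $e^{C\log^2g}$, and $v\ge e^{c\sqrt g}/J$, we obtain
$$\int_{E_g}\widetilde q_n\lesssim\frac\ell n\,e^{C\log^2g-c\sqrt g}+n^{-3}.$$
Sum over $g$, noting that $g_0\ge\log_4\ell$. This completes the proof of Theorem \ref{thm:upper}.
\end{proof}

\section{Branching near the slope 2}\label{sec:branch}

\begin{theorem}\label{thm:branch}
Fix $0<\alpha<\frac12$. Uniformly for $n^{\alpha-1}\le\eta\le n^{-\alpha}$,
$$\int_{A_\eta}q_n\,dt=\frac{6\log4+o(1)}{n}.$$
\end{theorem}

We keep the notation of Section \ref{sec:near}, and constants may now depend on $\alpha$. Put $M=n\eta$, $M'=Mn^{\alpha/4}$, and
$$Z_s=\sum_{Q\in\Q_s}\one_{\pi_tQ},\qquad\Delta_s=Z_{s+1}-Z_s=\sum_{Q\in\Q_s}\gamma_Q\quad\text{(a.e.)}.$$
Thus $q_n=|\{Z_n>0\}|$, $\int Z_s=L$ and $\|\Delta_s\|_1\lesssim\eta$.

For $t=2$, the points $4^su_Q$, $Q\in\Q_s$, are distinct integers. So for $t\in A_\eta$ we have $N_{s,a}\lesssim_a1$ as long as $4^s\eta\le1$. Applying this $O(1/\alpha)$ times gives
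\begin{equation}\label{eq:bdd}
N_{s,a}\lesssim_a1\qquad(s\le30\ell).
\end{equation}

We also record a consequence of cancellation. Let $t\in\mathcal G$ and $s'+\ell\le s\le\min(s'+2\ell,n)$. Let $\varphi$ be bounded by 2, supported in $[0,L]$ and of mean zero, and let $F$ be 1-Lipschitz. By \eqref{eq:bdd}, there are $O(4^{s'}m_n)$ pairs $(P,Q)\in\Q_{s'}\times\Q_s$ such that $\pi_tQ$ contains an endpoint of $\pi_tP$. Each such pair accounts for a jump of size at most 1 of $F(Z_{s'})$ on $\pi_tQ$. Hence
\begin{equation}\label{eq:first}
\int F(Z_{s'})\sum_{Q\in\Q_s}\varphi_Q\quad\text{is negligible.}
\end{equation}

Below, $s'=s-2\ell$, $k=\lceil30/\alpha\rceil+1$, and $\Omega_s=\{x:N_{s',k+2}(x)\le M'\}$.

\begin{lemma}[covariance]\label{lem:cov}
For $t\in A_\eta\cap\mathcal G$ outside a set of measure $O(n^{-3})$, the following holds. Let $20\ell\le s<n$ and $s'\le i\le s$. Let $w=1$, or $w=\one_{\Omega_s}F(Z_{s'})$ with $|F|\le1$. Then
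$$\int w\Delta_i\Delta_s=\one_{i=s}\,\frac\theta3\int wZ_{s'}+O(\ell\eta^2).$$
\end{lemma}

\begin{proof}
Write $\Delta_s=\sum_{R\in\Q_{s-\ell}}(\Delta_\ell)_R$. The function $w$ has $O(4^{s'})$ jumps. Near each of them, all multiplicities involved are $O(n)$, by \eqref{eq:bdd} and the definition of $\Omega_s$. So we may replace $w$ by $w(u_R)$ in the term indexed by $R$, with negligible error.

Write also $\Delta_i=\sum_{P'\in\Q_{s'}}(\Delta_{i-s'})_{P'}$. Consider first the terms in which $P'$ is $18\ell$-far from the ancestor of $R$ of level $s'$. Their absolute values sum to at most the function $\Sigma(t)$ of Lemma \ref{lem:far}, formed at level $s'$ with the kernel
$$(t,u)\mapsto\sum_{R\in\Q_\ell}\Big|\int\Delta_{i-s'}(x-u)\,(\Delta_\ell)_R(x)\,dx\Big| .$$
This kernel is $O(4^{4\ell})$-Lipschitz in $t$. By Plancherel and \eqref{eq:bdd}, its integral in $u$ is
$$\lesssim\sup_\xi|\widehat{\Delta_\ell}(\xi)|=\sup_\xi|\widehat\gamma(4^{-\ell}\xi)|\,\Theta_\ell(\xi).$$
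This is negligible for $t\in\mathcal G$, because $|\widehat\gamma(\zeta)|\lesssim\min(|\zeta|,1/|\zeta|)$. So outside a set of measure $O(n^{-3})$, the far terms total at most $n^{-5}$ for all $s$ and $i$.

The remaining terms lie inside a common square of level $s-20\ell$. Apply Lemma \ref{lem:core} in that square. If $Q\in\Q_s$ is regular relative to it, then $\gamma_Q$ interacts only with itself, and contributes $\one_{i=s}\,w(u_R)\rho_Q\theta/3$. The other $Q$ form a fraction $O(\ell\eta)$, and by \eqref{eq:bdd} each contributes $O(\eta\rho_Q)$. Finally,
$$\sum_Rw(u_R)\rho_R=L^{-1}\int wZ_{s-\ell}+O(n^{-20})=\int wZ_{s'}+O(\ell\eta).\qedhere$$
\end{proof}

For these $t$, Lemma \ref{lem:cov} with $w=1$ and \eqref{eq:first} give $\int Z_{s+1}^2-\int Z_s^2\lesssim\eta$ when $s\ge20\ell$. Therefore
\begin{equation}\label{eq:second}
\|N_{s,k+2}\|_2^2\lesssim\|Z_s\|_2^2\lesssim M\qquad(s\le n).
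\end{equation}

Covariances alone do not prevent many squares from splitting or dying at the same point. The next lemma does.

\begin{lemma}[no large jumps]\label{lem:jump}
Let $20\ell\le s<n$. Outside a set of $(t,x)\in A_\eta\times\R$ of measure $O(n^{-10})$, every $x\in\Omega_s$ satisfies
$$|Z_i(x)-Z_{s'}(x)|\lesssim Mn^{-\alpha/4}\qquad(s'\le i\le s+1).$$
\end{lemma}

\begin{proof}
Put $\rho=4^{-s'}$. Say that $P\in\Q_{s'}$ is \emph{$a$-critical} at $(t,x)$ if $|x-u_Q|\le a\eta\rho_Q$ for some $Q\subset P$ of level at most $s+1$. Let $Y$ be the number of 3-critical squares. The support of $\gamma$ lies within $\frac34\eta$ of the left endpoints of the level 1 intervals. So \eqref{eq:bdd} gives $|Z_i-Z_{s'}|\lesssim Y$, and it suffices to bound $Y$.

A \emph{chain} is a tuple $(P_1,\dots,P_j)$ in $\Q_{s'}$ such that $d_{i+1}\ge4^{3\ell}d_i$ for all $i<j$. Here $d_1=\rho$, and $d_i=|z_{P_i}-z_{P_1}|$ for $i\ge2$.

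\textbf{Step 1.} If $Y\ge Mn^{-\alpha/4}$, there are $\gtrsim Y^k$ chains of $k$ 3-critical squares. To see this, let the weight of a square be the number of 3-critical squares in it, and let $A_0=K_0$. Given $A_i$ of weight $Y_i$, follow heaviest children down to the first square $A_i'$ of weight at most $Y_i/2$. Its weight is at least $Y_i/8$. Let $A_{i+1}$ be its heaviest descendant $3\ell+1$ generations below. By \eqref{eq:bdd}, $A_i'$ is more than $3\ell+1$ generations above level $s'$, since its weight is large, and $Y_{i+1}\gtrsim Y_i$. Any choice of critical squares $P_1\subset A_{k-1}$ and $P_{k-i}\subset A_i\setminus A_i'$, $0\le i\le k-2$, is a chain.

\textbf{Step 2.} Let $I_j(a,b)$ be the integral over $(t,x)\in[1,2]\times\R$ of the number of chains $(P_1,\dots,P_j)$ of $a$-critical squares such that
\begin{equation}\label{eq:cap}
\#\{P\in\Q_{s'}:|z_P-z_{P_1}|\le d_j,\ |x-u_P|\le b\rho\}\le M'.
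\end{equation}
We claim that, for bounded $a$, $j\ge2$ and $b\ge4$,
\begin{equation}\label{eq:rec}
I_j(a,b)\lesssim\ell\eta M'\,I_{j-1}(a+1,b-1).
\end{equation}
Fix a chain and fix $x-u_{P_1}$. Varying $t$ then rotates the line about a point near $P_1$. Divide $[1,2]$ into intervals $T$ with $\rho/(2d_j)\le|T|\le\rho/d_j$. Suppose that the conditions hold at one point of $T$. Then on all of $T$:
\begin{itemize}
\item $P_1,\dots,P_{j-1}$ are $(a+1)$-critical, because their subsquares move by at most $2\cdot4^{-3\ell}\rho$ relative to $x$;
\item $|x-u_{P_j}|\le3\rho$, and \eqref{eq:cap} holds with $b-1$ in place of $b$.
\end{itemize}
The subsquares of $P_j$ move with speed $\approx d_j$ relative to $x$. So $P_j$ is $a$-critical on only a fraction $O(\ell\eta)$ of $T$. We may thus replace the conditions by the two listed ones, and gain a factor $O(\ell\eta)$. For given $t$, $x$ and $P_1$, at most $M'$ squares $P_j$ satisfy the second listed condition, as one sees from the farthest such square. That condition also implies \eqref{eq:cap} for the shorter chain, with $b-1$. This proves \eqref{eq:rec}.

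Since $I_1\lesssim1$, we get $I_k(3,k+2)\lesssim(\ell\eta M')^{k-1}$. By Step 1, the set where $x\in\Omega_s$ and $Y\ge Mn^{-\alpha/4}$ has measure $\lesssim(\ell n^{-\alpha/2})^{k-1}\lesssim n^{-10}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:branch}]
Discard a set of slopes of measure $O(n^{-3})$, so that Lemma \ref{lem:cov} and \eqref{eq:second} hold, and so that for each $s$ the exceptional set of $x$ in Lemma \ref{lem:jump} has measure at most $n^{-5}$. Fix $\tau\ge1$. For $0\le\lambda\le\tau/M$ put
$$\Phi(z)=1-e^{-\lambda z},\qquad F_s(\lambda)=\int\Phi(Z_s).$$
Let $22\ell\le s<n$, $G=Z_s-Z_{s'}$ and $G^*=|G|+|\Delta_s|$. By Lemma \ref{lem:cov}, $\|\Delta_s\|_2\lesssim\sqrt\eta$ and $\|G^*\|_2\lesssim\ell\sqrt\eta$. Taylor's formula gives
\begin{align*}
\Phi(Z_{s+1})-\Phi(Z_s)={}&\Phi'(Z_{s'})\Delta_s+\Phi''(Z_{s'})\big(G\Delta_s+\tfrac12\Delta_s^2\big)\\
&+O\big(\lambda^2|\Delta_s|\,G^*\min(1,\lambda G^*)\big).
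\end{align*}
The first term integrates to $O(\lambda^2n^{-20})$ by \eqref{eq:first}.

By \eqref{eq:second}, $\int_{\Omega_s^c}Z_{s'}\lesssim n^{-\alpha/4}$. Subtracting the two cases of Lemma \ref{lem:cov}, we get $\int_{\Omega_s^c}\Delta_s^2\lesssim\eta n^{-\alpha/4}$. By Cauchy--Schwarz, the last two terms contribute $O(\lambda^2\ell\eta n^{-\alpha/8})$ outside $\Omega_s$.

On $\Omega_s$, Lemma \ref{lem:cov} evaluates the second term. Lemma \ref{lem:jump} bounds the third by $O_\tau(\lambda^2\ell\eta n^{-\alpha/4})$; on its exceptional set we use $G^*\lesssim n$. Also $|F_s'-F_{s'}'|\le\|G\|_1\lesssim\ell\eta$. Altogether,
\begin{equation}\label{eq:pde}
F_{s+1}(\lambda)-F_s(\lambda)=-\frac\theta6\lambda^2F_s'(\lambda)+O_\tau\big(\lambda^2\eta n^{-\alpha/10}\big).
\end{equation}

Let $n/2\le m\le n$ and $\lambda_s=(M/\tau+(m-s)\theta/6)^{-1}$. Then $\lambda_{s+1}-\lambda_s=\frac\theta6\lambda_s\lambda_{s+1}$. Since $|F_s''|\lesssim M$, equation \eqref{eq:pde} gives
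$$F_{s+1}(\lambda_{s+1})-F_s(\lambda_s)=O_\tau\big(M^{-2}\eta n^{-\alpha/10}\big).$$
At $s=22\ell$ we have $F_s(\lambda_s)=(1+o(1))\lambda_s$, by \eqref{eq:bdd}. Summing over $s$,
\begin{equation}\label{eq:laplace}
F_m(\tau/M)=\frac1{M/\tau+m\theta/6}+o(1/M).
\end{equation}
Since $q_n\ge F_n$ and $\tau$ is arbitrary, $q_n\ge(6-o(1))/(n\theta)$.

For the upper bound, fix a small $\delta>0$. Put $m=\lceil(1-\delta)n\rceil$, $m'=n-m-\ell$ and $\lambda=\tau/M$. Then
$$q_n\le F_m(\lambda)+\int e^{-\lambda Z_m}\sum_{Q\in\Q_{m+\ell}}\big(\one_{\pi_tK_{m'}}\big)_Q .$$
Apply \eqref{eq:first} to $\varphi=\one_{\pi_tK_{m'}}-L^{-1}q_{m'}\one_{[0,L]}$. Up to a negligible error, the last integral is $L^{-1}q_{m'}(F_m'(\lambda)+O(\ell\eta))$. By concavity and \eqref{eq:laplace}, $F_m'(\lambda)\le F_m(\lambda)/\lambda\lesssim1/\tau$. Theorem \ref{thm:upper} gives $\int_{A_\eta}q_{m'}\lesssim1/(\delta n)$. Hence
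$$n\int_{A_\eta}q_n\le\frac{6\log4}{1-\delta}+\frac C{\tau\delta}+o(1).$$
Let $\tau\to\infty$ and then $\delta\to0$. This completes the proof of Theorem \ref{thm:branch}.
\end{proof}

\section{Favard length of $\mathcal K_n$ and area of $\mathbf B(\delta)$}\label{sec:end}

We now allow all $t>0$, so that $q_n(t)=\frac13|\mathcal C_n+t\mathcal C_n|$. Theorems A and B follow from this more precise statement.

\begin{theorem}\label{thm:main}
For every continuous function $\varphi$ on $[0,1]$,
$$\lim_{n\to\infty}\frac n{\log n}\int_0^1\varphi(t)\,q_n(t)\,dt=12\sum_{j\ge1}8^{-j}\varphi(2\cdot4^{-j}).$$
\end{theorem}

\begin{proof}
Let $\nu_n=\frac n{\log n}q_n\,dt$. We first show that $\nu_n\to6\delta_2$ weakly on $[1,2]$. There are $O(\log\log n)$ intervals $A_\eta$ with $\eta\ge\ell^{-2}$, and by Theorem \ref{thm:upper} their total $\nu_n$-mass tends to zero. By Theorem \ref{thm:branch}, those with $n^{\alpha-1}\le\eta\le n^{-\alpha}$ have total mass $6(1-2\alpha)+o(1)$. The rest have mass $O(\alpha)+o(1)$, by Theorem \ref{thm:upper} for $\eta\ge1/n$ and by $q_n\le1$ for $\eta<1/n$. Let $\alpha\to0$.

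Since $q_n(1/t)=q_n(t)/t$, it follows that $\nu_n\to\frac68\delta_{1/2}+6\delta_2$ on $[\frac12,2]$. For $t\le\frac12$,
$$\mathcal C_n+t\mathcal C_n=\{0,\tfrac34\}+\tfrac14(\mathcal C_{n-1}+4t\,\mathcal C_n),$$
and the two translates do not overlap. Hence $\frac12q_n(4t)\le q_n(t)\le\frac12q_{n-1}(4t)$. For $1\le j\le n/2$ and $t\in4^{-j}[\frac12,2]$, this gives
$$2^{-j}q_n(4^jt)\le q_n(t)\le2^{-j}q_{n-j}(4^jt).$$
So on this interval $\nu_n$ has mass $O(8^{-j})$, uniformly in $n$, and it converges to $6\cdot8^{-j}$ times the point mass at the right endpoint plus $6\cdot8^{-j-1}$ times the point mass at the left endpoint. The slopes $t\lesssim2^{-n}$ do not matter. Summing over $j$ proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem A]
By the symmetries of the square and the substitution $t=\tan\theta$,
$$\Fav(\mathcal K_n)=\frac{12}\pi\int_0^1\frac{q_n(t)}{(1+t^2)^{3/2}}\,dt .$$
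Apply Theorem \ref{thm:main}, noting that $8^{-j}(1+4\cdot16^{-j})^{-3/2}=(4^j+4^{1-j})^{-3/2}$.
\end{proof}

\begin{proof}[Proof of Theorem B]
Define $\mathbf B_n$ like $\mathbf B$, with $\mathcal C_n$ in place of $\mathcal C$. Its section at $x$ has length $3(1-x)q_n(t)$, where $t=x/(2-2x)$. Therefore
$$|\mathbf B_n|=6\int_0^\infty\frac{q_n(t)\,dt}{(1+2t)^3}=6\int_0^1\Big(\frac1{(1+2t)^3}+\frac1{(2+t)^3}\Big)q_n(t)\,dt .$$
By Theorem \ref{thm:main}, $\frac n{\log n}|\mathbf B_n|\to9\sum_{j\in\mathbb Z}(2^j+2^{-j})^{-3}$.

Choose $n$ with $4^{-n}<\delta\le4^{1-n}$. Then $\mathbf B_n\subset\mathbf B(\delta)$. Conversely, let $m=n-\lceil\sqrt n\rceil$. For $0\le x\le1$, the section of $\mathbf B(\delta)$ lies within $2\delta$ of the section of $\mathbf B_m$, which is a union of intervals of length at least $4^{-m}/2$. So
$$|\mathbf B(\delta)|\le(1+8\delta4^m)|\mathbf B_m|+O(\delta).$$
Since $n$ and $m$ are both asymptotic to $\log(1/\delta)/\log4$, Theorem B follows.
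\end{proof}

\begin{remark}
The proof leaves two natural questions unanswered.

\noindent\emph{(i)} Is the error term in Theorem A of order $1/n$?

\noindent\emph{(ii)} Does every non-collinear self-similar set, generated by $N$ homotheties of ratio $1/N$ with disjoint images, have Favard length $O((\log n)/n)$ in generation $n$? The argument of Section \ref{sec:dual} makes little use of the particular digits, but Section \ref{sec:test} depends on them.
\end{remark}

\end{document}
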